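\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Ceresa cycles of Fermat quotients]{Ceresa Cycles of Fermat Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\AJ}{{\rm AJ}}
\newcommand{\Gal}{{\rm Gal}}
\begin{document}

\begin{abstract}
We prove that only finitely many non-hyperelliptic Fermat quotient curves have a Ceresa cycle of finite order modulo algebraic equivalence. The same holds for the higher Ceresa cycles $W_k-W_k^-$, $1\leq k\leq g-2$.
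\end{abstract}
\maketitle

\section{Introduction}
Let $C$ be a smooth complex projective curve of genus $g$, mapped to its Jacobian $J$ by means of a base point. The Ceresa cycle
$$
\kappa(C)=C-(-1)_*C
$$
is homologous to zero. Its class modulo algebraic equivalence does not depend on the base point, and it vanishes if $C$ is hyperelliptic. (We count curves of genus at most one as hyperelliptic.) Put
$$
\T=\{\alpha=(\alpha_0,\alpha_1,\alpha_\infty)\in(\R/\Z)^3;\ \alpha_0+\alpha_1+\alpha_\infty=0\}.
$$
For a finite subgroup $G\subset\T$, the \emph{Fermat quotient} $C_G$ is the curve with function field
$$
\C(x)\big(x^{\alpha_0}(1-x)^{\alpha_1};\ \alpha\in G\big).
$$
These curves are the abelian coverings of $\BP^1$ unramified outside of $0,1,\infty$. Cyclic groups give the curves $y^m=x^a(1-x)^b$, and the $N$-torsion subgroup of $\T$ gives the Fermat curve $F_N$.

We consider the problem of deciding which Fermat quotients have a torsion Ceresa cycle. The following theorem solves it up to a finite set.

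\begin{theorem}\label{main1}
For all but finitely many finite subgroups $G\subset\T$, the following conditions are equivalent.
\begin{enumerate}
\item[i.] $\kappa(C_G)$ has finite order modulo algebraic equivalence.
\item[ii.] $C_G$ is hyperelliptic.
\item[iii.] One of the six equations
\begin{equation}\label{six}
2\alpha_i=0,\qquad \alpha_i=\alpha_j\quad(i\neq j)
\end{equation}
holds identically on $G$.
\end{enumerate}
In particular, the Ceresa cycle of every non-hyperelliptic Fermat quotient of sufficiently large genus has infinite order modulo algebraic equivalence.
\end{theorem}

Ceresa \cite{Ce83} showed that $\kappa(C)$ has infinite order modulo algebraic equivalence for a very general curve of genus at least three. For the Fermat quartic, Harris \cite{Ha83a,Ha83b} proved non-triviality by computing harmonic volumes, and Bloch \cite{Bl84} proved that the order is infinite. Kimura \cite{Ki00} obtained infinite order for the Klein quartic. Otsubo \cite{Ot12} and Tadokoro \cite{Ta10} expressed harmonic volumes of Fermat curves and of some of their quotients by values of ${}_3F_2$. This gives non-triviality for $F_N$ with $4\leq N\leq 1000$, but their criterion for infinite order requires an irrationality statement which cannot be checked numerically.

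Modulo rational equivalence, infinite order is known for Fermat curves of prime degree $p>7$ by Eskandari and Murty \cite{EM21}, and for certain cyclic quotients by Nemoto \cite{Ne24}. Other non-vanishing criteria can be found in \cite{ELS24,SS26}. As far as we know, Theorem \ref{main1} is new even for rational equivalence.

Exceptions do occur. Beauville and Schoen \cite{BS23} and Lilienfeldt and Shnidman \cite{LS21} found non-hyperelliptic cyclic quotients of $F_9$ and $F_{12}$ whose Ceresa cycles are torsion modulo algebraic equivalence. We do not determine the complete list of exceptions.

Instead of examining one harmonic volume at a time, we let the degree $n$ of the covering grow. The harmonic volumes of all the curves $C_G$ are given by a single piecewise analytic function on a torus. If $\kappa(C_G)$ is torsion, its relevant values are cyclotomic numbers whose denominators are polynomial in $n$. The Fourier coefficients on $G$ of a smoothed version of this function are then either zero or not too small. For large $n$ this is incompatible with the singularities along the walls where the Hodge types change.

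The result extends to cycles of higher dimension. Let $W_k\subset J$ be the image of the $k$-th symmetric product of $C$, and put $W_k^-=(-1)_*W_k$.

\begin{theorem}\label{main2}
There is a constant $g_0$ such that, for every non-hyperelliptic Fermat quotient of genus $g\geq g_0$ and every $1\leq k\leq g-2$, the cycle $W_k-W_k^-$ has infinite order modulo algebraic equivalence.
\end{theorem}

\section{Integrality of Harmonic Volumes}
We write $\e(x)=\exp(2\pi ix)$, and $\langle x\rangle\in[0,1)$ for the fractional part. An element $\alpha\in\T$ is \emph{regular} if none of its coordinates is zero. A regular element is of \emph{type} 1 if $\langle\alpha_0\rangle+\langle\alpha_1\rangle<1$, and of type 2 otherwise. Thus $\alpha$ and $-\alpha$ have different types.

A \emph{triple} is an element $\tau=(\alpha,\beta,\gamma)\in\T^3$ with $\alpha+\beta+\gamma=0$. It is regular if its three members are, that is, if
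$$
Q(\tau)=\prod_{j\in\{0,1,\infty\}}(1-\e(\alpha_j))(1-\e(\beta_j))(1-\e(\gamma_j))
$$
is not zero. A regular triple of finite order is of \emph{level three} if $h\alpha$, $h\beta$, $h\gamma$ have the same type for some $h$ prime to this order. Let $\sR$ be the ring of functions on regular triples generated over $\Q$ by the $\e(\pm\alpha_j)$, $\e(\pm\beta_j)$, $\e(\pm\gamma_j)$ and $1/Q$.

For positive $a,b,a',b'$ put
\begin{equation}\label{defI}
I(a,b;a',b')=\iint_{0<x<y<1}\frac{x^{a-1}(1-x)^{b-1}}{B(a,b)}\cdot\frac{y^{a'-1}(1-y)^{b'-1}}{B(a',b')}\,dx\,dy,
\end{equation}
where $B(\ ,\ )$ is the beta function. We set
$$
I(\alpha,\beta)=I(\langle\alpha_0\rangle,\langle\alpha_1\rangle;\langle\beta_0\rangle,\langle\beta_1\rangle)
$$
if $\alpha$ and $\beta$ are both of type 1, and $I(\alpha,\beta)=I(-\alpha,-\beta)$ if both are of type 2.

Given a subgroup $G\subset\T$ of order $n$, we put $m=2n$, $\zeta=\e(1/m)$, $K=\Q(\zeta)$ and $\sO=\Z[\zeta]$. For $h\in(\Z/m)^*$, let $\sigma_h$ be the automorphism of $K$ with $\sigma_h(\zeta)=\zeta^h$.

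\begin{proposition}\label{prop}
There is a function $R\in\sR$ with the following property. For a regular triple $\tau=(\alpha,\beta,\gamma)$ in which $\alpha$ and $\beta$ have the same type, put
\begin{equation}\label{defV}
V(\tau)=-\frac{(1-\e(\gamma_0))(1-\e(\gamma_1))}{1-\e(\gamma_0+\gamma_1)}\cdot I(\alpha,\beta)+R(\tau).
\end{equation}
For any other regular triple put $V(\tau)=V(\tau')$, where $\tau'$ is the unique cyclic permutation of $\tau$ whose first two members have the same type.

Let $G\subset\T$ be a subgroup of order $n$ such that $\kappa(C_G)$ is torsion modulo algebraic equivalence. Then every triple $\tau\in G^3$ of level three satisfies
$$
48\,n^{13}\,V(\tau)\in\sO\qquad\text{and}\qquad V(h\tau)=\sigma_h V(\tau)\quad\text{for all }h\in(\Z/m)^*.
$$
\end{proposition}

\begin{proof}
Write $C=C_G$ and let $\Gamma$ be the Galois group of $C\to\BP^1$, so that $G$ is the character group of $\Gamma$. Both $C$ and the action of $\Gamma$ are defined over $K$.

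The principal branches of the functions $x^{\alpha_0}(1-x)^{\alpha_1}$ lift the closed upper and lower half planes to two triangles $\Delta^+,\Delta^-\subset C$, adjacent along a lift of $[0,1]$. We orient both by the order $(0,1,\infty)$ of their vertices. The fundamental cycle of $C$ is then $\sum_{\rho\in\Gamma}\rho(\Delta^+-\Delta^-)$.

For $\alpha\in G$ of type 1, with $a=\langle\alpha_0\rangle$ and $b=\langle\alpha_1\rangle$, put
$$
f_\alpha(x)=B(a,b)^{-1}\int_0^x s^{a-1}(1-s)^{b-1}ds.
$$
For $\alpha$ of type 2 put $f_\alpha=\overline{f_{-\alpha}}$. The differential $df_\alpha$ extends to a holomorphic, respectively antiholomorphic, form $\varphi_\alpha$ on $C$, on which $\Gamma$ acts by $\alpha$. The $\varphi_\alpha$ with $\alpha\in G$ regular are a basis of $H^1(C,\C)$. (See \cite[Section 4.1]{Ot12} for the Fermat curve, and take invariants.)

Let $f_\alpha^\pm$ be the restriction of $f_\alpha$ to $\Delta^\pm$. One has $f_\alpha^\pm(0)=0$, $f_\alpha^\pm(1)=1$ and
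\begin{equation}\label{glue}
\begin{aligned}
f_\alpha^+&=\e(\alpha_0)f_\alpha^-&&\text{on }[-\infty,0],\\
f_\alpha^+-1&=\e(-\alpha_1)(f_\alpha^--1)&&\text{on }[1,\infty].
\end{aligned}
\end{equation}
Solving these equations at $\infty$ gives
\begin{equation}\label{vertex}
f_\alpha^-(\infty)=\frac{1-\e(\alpha_1)}{1-\e(\alpha_0+\alpha_1)},\qquad f_\alpha^+(\infty)=\e(\alpha_0)f_\alpha^-(\infty).
\end{equation}
Recall that $1-\xi$ divides $n$ for every $n$-th root of unity $\xi\neq1$. So the integral of $\varphi_\alpha$ along any edge of the triangulation lies in $n^{-1}\sO$, and $\sigma_h$ maps it to the integral of $\varphi_{h\alpha}$. For the edges over $[0,1]$ it is a root of unity. Every loop in $C$ is homotopic to a loop made of such edges, hence
\begin{equation}\label{integral}
\varphi_\alpha\in H^1(C,\Z)\otimes\sO\qquad\text{and}\qquad(1\otimes\sigma_h)\varphi_\alpha=\varphi_{h\alpha}.
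\end{equation}

We identify $J$ with $H_1(C,\R)/H_1(C,\Z)$, and we represent cohomology classes on $J$ by invariant forms. For a regular triple $\tau\in G^3$ let $\varphi_\tau=\varphi_\alpha\wedge\varphi_\beta\wedge\varphi_\gamma$. The Abel--Jacobi invariant of a homologically trivial $1$-cycle $Z$ on $J$ is the homomorphism
$$
\AJ(Z):H^3(J,\Z)\longrightarrow\R/\Z
$$
given by integration over a $3$-chain with boundary $Z$. We use the vertex $0$ of $\Delta^+$ as base point for $u:C\to J$.

The next claim is a variant of the formulas of Harris, Tadokoro and Otsubo; compare \cite[Section 4.2]{Ot12}. We prove it directly, because we need one real lifting which works for all Hodge types.

\begin{claim}\label{lift}
There is a function $R\in\sR$, independent of $G$, and a homomorphism $\lambda:H^3(J,\Z)\to\R$ such that
$$
6n^{12}\big(\lambda-\AJ(\kappa(C))\big)=0\ \text{ modulo }\Z,
$$
and such that the $\C$-linear extension of $\lambda$ satisfies $\lambda(\varphi_\tau)=2nV(\tau)$ for all regular triples $\tau\in G^3$.
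\end{claim}

\begin{proof}
Let $\eta=\sum c_\alpha\varphi_\alpha$ be in $H^1(C,\Z)$. Applying the projectors of $\Gamma$ shows that $nc_\alpha\varphi_\alpha$ has periods in $\sO$. The period of $\varphi_\alpha$ along the Pochhammer loop is $(1-\e(\alpha_0))(1-\e(\alpha_1))$, so $c_\alpha\in n^{-3}\sO$. By (\ref{integral}) we have $c_{h\alpha}=\sigma_hc_\alpha$. Hence the integral of $\eta$ along any edge lies in $\Q\cap n^{-4}\sO=n^{-4}\Z$. Thus $u$ maps all the vertices to $n^4$-torsion points.

For an edge $e$, lift $u(e)$ to $H_1(C,\R)$ and take the cone $c_e$ over it from its initial point. The boundary of $c_e$ is $u(e)$ minus its chord. For a triangle $\Delta$, lift $u(\Delta)$ and let $\bar\Delta$ be the affine triangle with the same vertices. Then
$$
S(\Delta)=u(\Delta)-c_{01}-c_{1\infty}+c_{0\infty}-\bar\Delta
$$
is a cycle in the vector space $H_1(C,\R)$, so it bounds a $3$-chain there. Project these chains to $J$ and add them with the signs of the fundamental cycle. The cones cancel, and we obtain a chain $\Pi$ with
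$$
\partial\Pi=u(C)-\bar C,
$$
where $\bar C$ is a sum of affine triangles with $n^4$-torsion vertices.

The complex of ordered affine simplices with vertices in $n^{-4}H_1(C,\Z)$ is a free resolution of $\Z$ over the group ring of $H_1(C,\Z)$. Its quotient by this group therefore computes $H_*(J,\Z)$. So $\bar C-(-1)_*\bar C$ bounds a sum of such simplices, over which an integral invariant $3$-form has integral in $(6n^{12})^{-1}\Z$. Since $-1$ changes the sign of invariant $3$-forms, $\lambda=2\int_\Pi$ has the first property.

To compute $\lambda(\varphi_\tau)$ we may assume that $\alpha$ and $\beta$ have the same type. Map $H_1(C,\R)$ to $\C^3$ by
$$
(z_1,z_2,z_3)=(\varphi_\alpha,\varphi_\beta,\varphi_\gamma).
$$
The elements of $\Gamma$ act there by diagonal matrices of determinant one. By Stokes' formula,
$$
\lambda(\varphi_\tau)=2n(v^+-v^-),\qquad\text{where }v^\pm=\int_{S(\Delta^\pm)}z_3\,dz_1\wedge dz_2.
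$$
The form $dz_1\wedge dz_2$ vanishes on $u(\Delta^\pm)$, because $\varphi_\alpha$ and $\varphi_\beta$ have the same Hodge type. By (\ref{vertex}), the integrals of $dz_1\wedge dz_2$ and of $z_3\,dz_1\wedge dz_2$ over $\bar\Delta^\pm$ are values at $\tau$ of fixed elements of $\sR$. We write $\equiv$ for equality up to such a value.

Put $A=\e(\gamma_0)$ and $A'=\e(\gamma_1)$. Let $x_1,x_2,x_3$ be the integrals of $dz_1\wedge dz_2$ over the cones $c_{01},c_{1\infty},c_{0\infty}$ of $\Delta^-$. By (\ref{glue}) the corresponding integrals for $\Delta^+$ are $x_1$, $A'x_2$, $A^{-1}x_3$. As $dz_1\wedge dz_2$ is exact,
$$
x_1+x_2-x_3\equiv0\qquad\text{and}\qquad x_1+A'x_2-A^{-1}x_3\equiv0.
$$
It follows that $(1-AA')x_2\equiv-(1-A)x_1$.

Again by (\ref{glue}), the contributions of $c_{01}$ and $c_{0\infty}$ to $v^+-v^-$ cancel, and $(z_3-1)\,dz_1\wedge dz_2$ has the same integral over the two cones $c_{1\infty}$. Therefore
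$$
v^+-v^-\equiv(1-A')x_2\equiv-\frac{(1-A)(1-A')}{1-AA'}\,x_1.
$$
Finally $x_1=\int_0^1f_\alpha\,df_\beta-\frac12=I(\alpha,\beta)-\frac12$. This gives (\ref{defV}).
\end{proof}

By (\ref{integral}), the span of the $\varphi_\tau$ with $\tau\in G^3$ of level three is defined over $\Q$. Let $L$ be its intersection with $H^3(J,\Z)$, and let $\nu$ be the restriction of $\AJ(\kappa(C))$ to $L$. For every prime $\ell$, the submodule $L\otimes\Z_\ell$ of the \'etale cohomology is stable under $\Gal(\bar\Q/K)$, since this group commutes with $\Gamma$. As in Bloch's work on $F_4$ \cite{Bl84}, the Galois action will control the torsion.

\begin{claim}\label{invariant}
The homomorphism $\nu$ takes values in $\Q/\Z$. For each $\ell$ its $\ell$-primary part, viewed as a map $L\otimes\Z_\ell(1)\to\Q_\ell/\Z_\ell$, is invariant under $\Gal(\bar\Q/K)$.
\end{claim}

\begin{proof}
Let $\tau$ be of level three. The tensors $\varphi_{h\alpha}\otimes\varphi_{h\beta}\otimes\varphi_{h\gamma}$ span a rational sub-Hodge structure of $H^1(C,\Q)^{\otimes3}$ with a non-zero $(3,0)$-part. It has dimension one over a cyclotomic quotient field of $\Q[\Gamma^3]$. Its largest sub-Hodge structure of type $\{(2,1),(1,2)\}$ is a proper subspace over this field, hence zero.

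Now $L\otimes\Q$ is a quotient of a sum of such Hodge structures. By semisimplicity it has no non-zero morphism to $H^1(Y,\Q)(-1)$, for any smooth projective curve $Y$. So $\AJ(Z)|_L=0$ for every algebraically trivial cycle $Z$.

Some multiple of $\kappa(C)$ is algebraically trivial over $\C$, hence over $\bar\Q$ by specialization. The algebraically trivial classes form a divisible subgroup of ${\rm CH}_1(J_{\bar\Q})$. Therefore $\kappa(C)$ is algebraically equivalent to a torsion element $Z\in{\rm CH}_1(J_{\bar\Q})$, and $\nu=\AJ(Z)|_L$.

Bloch \cite{Bl79} constructed a Galois equivariant map from the $\ell$-primary torsion of ${\rm CH}_1(J_{\bar\Q})$ to
$$
H^{2g-3}(J_{\bar\Q},\Q_\ell/\Z_\ell(g-1))={\rm Hom}\big(H^3(J_{\bar\Q},\Z_\ell(1)),\Q_\ell/\Z_\ell\big).
$$
On homologically trivial torsion classes it agrees with $\AJ$ \cite[Proposition 3.7]{Bl79}. Every conjugate of $Z$ over $K$ is algebraically equivalent to $Z$, so its Abel--Jacobi invariant has the same restriction to $L$. This proves the invariance.
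\end{proof}

We extend $\nu$ to an $\sO$-linear map $L\otimes\sO\to K/\sO$.

\begin{claim}\label{killed}
If $\tau\in G^3$ is of level three, then $24n^3\,\nu(\varphi_\tau)=0$.
\end{claim}

\begin{proof}
The geometric Frobenius at a prime $\mathfrak p\nmid m\ell$ of $K$ multiplies $\varphi_\alpha$ by a Jacobi sum $\psi_\alpha(\mathfrak p)\in\sO$; see \cite[Section 7]{De82}. By Weil's theorem \cite{We52}, the multiplicative extension of $\psi_\alpha$ to ideals satisfies
$$
\psi_\alpha(x\sO)=\prod_h\sigma_h(x)^{\epsilon_h}\qquad\text{for }x\in\sO,\ x\equiv1\bmod m^2,
$$
with exponents $\epsilon_h\in\{0,1\}$ such that $\epsilon_h+\epsilon_{-h}=1$.

Let $\mathfrak a\subset\sO\otimes\Z_\ell$ be the annihilator of the $\ell$-primary part of $\nu(\varphi_\tau)$. It is an open ideal. Multiply the characters $\psi_\alpha,\psi_\beta,\psi_\gamma$ and divide by the norm, to account for the Tate twist. Claim \ref{invariant} gives integers $d_h\in\{-1,0,1,2\}$, with $d_h+d_{-h}=1$, such that
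\begin{equation}\label{annih}
\prod_h\sigma_h(x)^{d_h}-1\in\mathfrak a
\end{equation}
for all $x\in\sO$ prime to $\ell$ with $x\equiv1\bmod m^2$. By approximation, this holds for all units $x$ of $\sO\otimes\Z_\ell$ with $x\equiv1\bmod m^2$.

Assume first that $\ell$ divides $3m$. Let $q$ be the largest power of $\ell$ dividing $m^2$ if $\ell\mid m$, and let $q=3$ otherwise. For $x=1+q\zeta^j$, the element (\ref{annih}) is congruent to $q\sum_hd_h\zeta^{jh}$ modulo $q^2$. Multiply it by $\zeta^j+\zeta^{-j}$ and sum over $j\in\Z/m$. We find an element of $\mathfrak a$ congruent to $qm(d_1+d_{-1})=qm$ modulo $q^2$. Since $q/m\in\ell\Z_\ell$, this element is $qm$ times a unit. So $3m^3\in\mathfrak a$.

Assume next that $\ell\nmid3m$. Then $\ell\geq5$, as $m$ is even. Suppose that $\mathfrak a$ is contained in a prime $\mathfrak l$, with residue field of order $\ell^f$. Given $h$, choose $x$ such that $\sigma_h(x)$ generates the multiplicative group of this field and is congruent to $1$ modulo the other primes over $\ell$. Then (\ref{annih}) says that $\ell^f-1$ divides
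$$
\sum_{i=0}^{f-1}d_{h\ell^i}\,\ell^i.
$$
This sum has absolute value at most $2(\ell^f-1)/(\ell-1)<\ell^f-1$, so it is zero. Hence $\ell\mid d_h$, and $d_h=0$. This holds for every $h$, contrary to $d_h+d_{-h}=1$. So $\mathfrak a$ is the unit ideal.

In both cases $\mathfrak a$ contains $3m^3=24n^3$.
\end{proof}

By Claims \ref{lift} and \ref{invariant} we have $\lambda(L)\subset\Q$. Together with (\ref{integral}) this gives $V(h\tau)=\sigma_hV(\tau)$. By Claims \ref{lift} and \ref{killed}, the number $24n^{12}\lambda(\varphi_\tau)=48n^{13}V(\tau)$ lies in $\sO$.
\end{proof}

The triples form a torus of dimension four. In its universal covering, the connected components of the set of regular triples are bounded convex polytopes. We call them \emph{chambers}.

\begin{addendum}\label{add}
There is an integer $k_0\geq 1$ such that the restriction of $Q^{k_0}V$ to any chamber extends to a real analytic function on a neighbourhood of the closure of this chamber.
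\end{addendum}

\begin{proof}
Cut the domain in (\ref{defI}) into the three parts $y<\frac12$, $x>\frac12$ and $x<\frac12<y$, and omit the beta factors for a moment. Substituting $x=ys$ turns the first part into
$$
\int_0^{1/2}\!\!\int_0^1y^{a+a'-1}s^{a-1}(1-ys)^{b-1}(1-y)^{b'-1}\,ds\,dy.
$$
This extends meromorphically to the region where the four parameters have real part $>-\frac12$, with at most simple poles along $a=0$ and $a+a'=0$. In the same way, the second part has at most simple poles along $b'=0$ and $b+b'=0$, and the third along $a=0$ and $b'=0$. Since
$$
\frac1{B(a,b)}=\frac{ab}{a+b}\cdot\frac{\Gamma(a+b+1)}{\Gamma(a+1)\Gamma(b+1)},
$$
the function $(a+b)(a'+b')(a+a')(b+b')\,I$ is holomorphic in this region.

On a chamber the types are constant. We may assume that (\ref{defV}) applies, and then $a,b,a',b'$ are affine functions with values in $(0,1)$. Up to sign, the four linear factors above are congruent modulo $\Z$ to $\alpha_\infty,\beta_\infty,\gamma_0,\gamma_1$. So their product divides $Q$. All other denominators in (\ref{defV}) divide a power of $Q$.
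\end{proof}

\section{Ceresa Cycles of Infinite Order}
We will often describe an element of $\T$ by its first two coordinates. Permuting the three coordinates does not change the isomorphism class of $C_G$. An infinite closed subgroup $T\subset\T$ is either $\T$ or the kernel of a non-trivial character. In particular, its group of components $T/T^0$ is cyclic.

\begin{lemma}\label{wall}
Let $T\subset\T$ be an infinite closed subgroup on which none of the equations {\rm(\ref{six})} holds identically. After a permutation of the coordinates, there are a connected component $T_1$ of $T$ and an integer $t\geq2$ such that the map
$$
\tau(\alpha)=(\alpha,\,t\alpha,\,-(t+1)\alpha)
$$
has the following properties.
\begin{enumerate}
\item[a.] For some $\alpha\in T_1$, the three members of $\tau(\alpha)$ are regular of type 1.
\item[b.] The function $\Psi=(Q^{k_0}V)\circ\tau$ has no real analytic extension to $T_1$.
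\end{enumerate}
\end{lemma}

\begin{proof}
If $\dim T=1$, we may assume that $T^0$ has direction $(a,b,-a-b)$, with coprime integers $a\geq b\geq0$. This leaves three cases. In each of them we specify $T_1$, a second component $T_2$, and a path $\alpha(s)$ in $T_1$ of period one.
\begin{enumerate}
\item[A.] Either $\dim T=1$ and $a>b>0$, or $T=\T$, in which case we put $(a,b)=(2,1)$. Take $T_1=T_2=T^0$ and $\alpha(s)=(as,bs)$.
\item[B.] $T=\{k\alpha_1=0\}$ with $k\geq3$. Take $T_1=T_2=\{\alpha_1=\frac1k\}$ and $\alpha(s)=(s,\frac1k)$, and require $t\equiv1\bmod k$.
\item[C.] $T=\{k(\alpha_1-\alpha_0)=0\}$ with $k\geq2$. Take $T_1=\{\alpha_1-\alpha_0=\frac1k\}$, $T_2=T^0$ and $\alpha(s)=(s,s+\frac1k)$, and require $t\equiv0\bmod k$.
\end{enumerate}
Any non-empty open subset of $T_1$ is mapped onto $T_2$ by all sufficiently large admissible $t$. So a) holds for all such $t$, provided that there is a triple $(\alpha,\beta,\gamma)$ of elements of type 1 with $\alpha\in T_1$ and $\beta\in T_2$.

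In case A, let $E\subset T^0$ be the open set of elements of type 1. The sets $E$ and $-E$ are disjoint and their union is dense. If there were no such triple, the open set $E+E$ would be disjoint from $-E$, hence contained in the closure $\bar E$. Then $\bar E$ would be a closed subsemigroup of a compact group, hence a subgroup. This is impossible, since $\bar E$ does not meet $-E$.

In case B, take the three elements $(\frac{1-c}2,c)$ with $c=\frac1k,\frac1k,1-\frac2k$. In case C, take $(c,c+\frac1k)$, $(c,c)$ and $(c+\frac1k,c)$, with $c=\frac13(1-\frac1k)$.

We turn to b). For small $s>0$ the triple $\tau(\alpha(s))$ is regular, and its first two members are of type 1. For these $s$ we have $I(\alpha(s),t\alpha(s))=\phi(s)$, where in the three cases $\phi(s)$ is
$$
I(as,bs;tas,tbs),\qquad I(s,\tfrac1k;ts,\tfrac1k),\qquad I(s,s+\tfrac1k;ts,ts).
$$
These formulas define $\phi$ as a real analytic function on $(0,\infty)$.

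Suppose that $\Psi$ extends analytically to $T_1$. Solving (\ref{defV}) for $I$, we see that for small $s>0$ the function $\phi$ is a quotient of two real analytic functions on $\R$ of period one. By analytic continuation, $\phi(s+1)=\phi(s)$ for all $s>0$. If $\phi$ has a limit at $\infty$, it must then be constant. So it is enough to show that $\phi$ has different limits at $0$ and at $\infty$.

By (\ref{defI}), $\phi(s)$ is the probability that $X<X'$, for two independent random variables with beta distributions. Recall that a variable with parameters $(p,q)$ can be written as $Y_p/(Y_p+Y_q)$, with independent gamma variables $Y_p$ and $Y_q$. For $p\to0$, the variable $-p\log Y_p$ tends in law to an exponential variable of mean one. For $p\to\infty$, the variable $(Y_p-p)/\sqrt p$ tends in law to a standard normal one.

In case A, as $s\to0$, each of $X,X'$ is close to $1$ with limiting probability $a/(a+b)$, and close to $0$ otherwise. If both are close to $0$, the event $X<X'$ has limiting probability $t/(t+1)$. If both are close to $1$, it has limiting probability $1/(t+1)$. Hence
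$$
\phi(0^+)=\frac{1}{(a+b)^2}\Big(ab+\frac{tb^2+a^2}{t+1}\Big)=\frac12+\frac{(b-a)(t-1)}{2(a+b)(t+1)}\neq\frac12.
$$
As $s\to\infty$, the variable $\sqrt s\,(X'-X)$ tends in law to a non-degenerate centred normal variable. So $\phi(\infty)=\frac12$.

In case C, the same argument gives $\phi(\infty)=\frac12$. As $s\to0$, the variable $X$ is close to $0$, while $X'$ is close to either end point with probability $\frac12$. So $\phi(0^+)=\frac12+\frac t{2(t+1)}$.

In case B we have $\phi(0^+)=\frac t{t+1}$. As $s\to\infty$, the variables $s(1-X)$ and $ts(1-X')$ tend in law to independent gamma variables of parameter $\frac1k$. Therefore
$$
1-\phi(\infty)=B(\tfrac1k,\tfrac1k)^{-1}\int_0^{1/(t+1)}\big(x(1-x)\big)^{\frac1k-1}dx\geq\frac{k\,(t+1)^{-1/k}}{B(\frac1k,\frac1k)}.
$$
For large $t$ this exceeds $\frac1{t+1}=1-\phi(0^+)$.
\end{proof}

\begin{lemma}\label{dense}
Let $T$ be as in Lemma \ref{wall}. Let $G_1,G_2,\ldots$ be finite subgroups of $T$ such that every non-empty open subset of $T$ meets $G_i$ for all large $i$. Then $\kappa(C_{G_i})$ has infinite order modulo algebraic equivalence for all large $i$.
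\end{lemma}

\begin{proof}
Choose $T_1$ and $t$ as in Lemma \ref{wall}, and write $Q$ for $Q\circ\tau$. Let $T^*$ be the union of the components of $T$ which have the same order in $T/T^0$ as $T_1$.

\begin{claim}\label{equi}
There are finitely many characters $\chi_1,\ldots,\chi_l$ of $T$, all non-trivial on $T^0$, such that $\tau(\alpha)$ is of level three for every torsion point $\alpha\in T^*$ at which $P=\prod_j(1-\chi_j)$ does not vanish.
\end{claim}

\begin{proof}
Let $\Omega\subset T_1$ be the non-empty open set of points with property a) of Lemma \ref{wall}. For a torsion point $\alpha$, consider the orbit formed by the $h\alpha$ with $h$ prime to the order of $\alpha$. If this orbit meets $\Omega$, then $\tau(\alpha)$ is of level three.

If the claim is false, there is a sequence of torsion points of $T^*$ whose orbits avoid $\Omega$, and which eventually leaves the kernel of every character $\chi$ that is non-trivial on $T^0$. Applying this to the powers of $\chi$, we see that the order $d$ of $\chi(\alpha)$ tends to infinity along the sequence. The mean of $\chi$ over the orbit is the mean of the primitive $d$-th roots of unity, which tends to zero. Moreover each orbit is evenly distributed among the components of $T^*$. By Weyl's criterion the orbits become equidistributed in $T^*$, so they eventually meet $\Omega$. This is a contradiction.
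\end{proof}

The zero set of $Q$ cuts $T^*$ into finitely many intervals or convex polygons. By Addendum \ref{add}, the restriction of $\Psi$ to each of them continues analytically across its boundary. By Lemma \ref{wall} b), there is a wall in $T_1$ along which the continuations $\Psi_+$ and $\Psi_-$ from the two sides are different analytic functions. Indeed, otherwise the continuations would also agree around every vertex, and $\Psi$ would extend analytically to $T_1$.

Locally this wall has an equation $y=0$, where $y=\alpha_j-{\rm const}$ for some $j$. If $\dim T=1$, the wall is a point and we take $j=0$. We let $\Psi_+$ belong to the side $y>0$. Near a general point $x_0$ of the wall we can write
$$
P\cdot(\Psi_+-\Psi_-)=y^{r_0}\cdot({\rm unit}),\qquad Q=y^{r_1}\cdot({\rm unit}),
$$
with integers $r_0\geq0$ and $r_1\geq1$. Put
$$
N=r_0+56r_1+58,\qquad M=(r_1+1)(N+1),\qquad r=r_0+r_1(N+1).
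$$
Define $\Phi=P\,Q^{N+1}\Psi$ at the points of $T^*$ where $Q\neq0$, and $\Phi=0$ elsewhere on $T$. The function $\Phi$ is of class $C^N$. From now on, the implied constants depend only on these data.

Let $G=G_i$, of order $n$, and assume that $\kappa(C_G)$ is torsion modulo algebraic equivalence. Note that $n$ tends to infinity with $i$. By the box principle, for large $i$ there is a non-zero element $\delta\in G\cap T^0$ with
\begin{equation}\label{short}
|\delta|\ll n^{-1/2},
\end{equation}
where $|\delta|$ is the largest distance of a coordinate to $\Z$. If $T=\T$, we permute the coordinates of $G$ so that the $j$-th coordinate of $\delta$ is the largest. This affects neither the curve nor the density assumption. Replacing $\delta$ by $-\delta$ if necessary, we may thus assume in all cases that translation by $\delta$ increases $y$ by an amount $\gg|\delta|$. We will estimate the iterates of the difference operator
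$$
D\Phi(\alpha)=\Phi(\alpha+\delta)-\Phi(\alpha)
$$
on $G$ in two ways.

For a character $\chi$ of $G$ put
$$
\hat\Phi(\chi)=\frac1n\sum_{\alpha\in G}\Phi(\alpha)\overline{\chi(\alpha)}.
$$
By Claim \ref{equi} and Proposition \ref{prop}, we have $48n^{13}\Phi(\alpha)\in\sO$ and $\Phi(h\alpha)=\sigma_h\Phi(\alpha)$ for all $\alpha\in G$. Hence
$$
48\,n^{14}\,\hat\Phi(\chi)\in\Z.
$$
On the other hand $|D^N\Phi|\ll|\delta|^N$, since $\Phi$ is of class $C^N$. Therefore
$$
|\chi(\delta)-1|^N\cdot|\hat\Phi(\chi)|\ll|\delta|^N.
$$
It follows that $|\chi(\delta)-1|\ll n^{14/N}|\delta|$ whenever $\hat\Phi(\chi)\neq0$. As $M/N\leq2(r_1+1)$, Fourier inversion gives
\begin{equation}\label{upper}
\max_G|D^M\Phi|\leq\sum_\chi|\hat\Phi(\chi)|\cdot|\chi(\delta)-1|^M\ll n^{28r_1+29}\,|\delta|^M.
\end{equation}

Near $x_0$ write $\Phi=P\,Q^{N+1}\Psi_-+H$. The first summand is analytic, so its $M$-th difference is $O(|\delta|^M)$. Thus the bound (\ref{upper}) also holds for $D^MH$ at the points of $G$ close to $x_0$. The function $H$ vanishes for $y\leq0$, and $|H|\gg y^r$ for $y>0$.

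Choose a point of $G$ which tends to $x_0$ as $i$ grows. Translating it by a multiple of $\delta$, we obtain $x\in G$ with
$$
y(x-\delta)\leq0<y(x).
$$
Since each step changes $y$ by an amount $\gg|\delta|$, the point $x$ still tends to $x_0$. Now
\begin{align*}
D^MH(x-M\delta)&=H(x),\\
D^MH(x-(M-1)\delta)&=H(x+\delta)-M\,H(x).
\end{align*}
Since $y(x+\delta)\gg|\delta|$, we obtain
$$
|\delta|^r\ll|H(x+\delta)|\ll n^{28r_1+29}\,|\delta|^M.
$$
But $M-r=56r_1+59$, so (\ref{short}) gives $1\ll n^{-1/2}$. This is impossible for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $2\alpha_1=0$ on $G$, the subgroup defined by $\alpha_1=0$ has index at most two and corresponds to a rational curve. If $\alpha_0=\alpha_1$ on $G$, then $C_G$ is the curve $y^n=x(1-x)$, which is quadratic in $x$. So iii) implies ii), and ii) implies i), for every $G$.

Suppose that infinitely many groups $G$ satisfy i) but not iii). The closed subgroups of $\T$ satisfy the descending chain condition. So there is a minimal closed subgroup $T$ which contains infinitely many of these groups, say $G_1,G_2,\ldots$. The group $T$ is infinite, and none of the equations (\ref{six}) holds identically on it. By minimality, a non-trivial character of $T$ is trivial on only finitely many $G_i$. Hence the $G_i$ become equidistributed in $T$. This contradicts Lemma \ref{dense}.
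\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We work with cycles with rational coefficients modulo algebraic equivalence. Let $C=\sum_{s\geq0}C_{(s)}$ be the Beauville decomposition \cite{Be04}. The map $(-1)_*$ acts on the $s$-th summand by $(-1)^s$, the Pontryagin product $*$ is additive in $s$, and $C_{(0)}=\theta^{g-1}/(g-1)!$ for the theta divisor $\theta$. Since $k!\,W_k=C^{*k}$, the equality $W_k=W_k^-$ implies
\begin{equation}\label{pont}
C_{(0)}^{*(k-1)}*C_{(1)}=0.
\end{equation}

By \cite{Be10}, intersection with $\theta$ and Pontryagin product with $C_{(0)}$ are the raising and lowering operators of an action of $\mathfrak{sl}_2$. The $s$-th summand in codimension $p$ has weight $2p-g-s$. The class $\theta\cdot C_{(1)}$ is a zero-cycle of degree zero, so it vanishes. Thus $C_{(1)}$ is either zero or a highest weight vector of weight $g-3$. As $k-1\leq g-3$, equation (\ref{pont}) forces $C_{(1)}=0$.

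By Polishchuk's relations \cite{Po05}, the vanishing of $C_{(1)}$ implies that of all $C_{(s)}$ with $s\geq1$. So $\kappa(C)$ is torsion modulo algebraic equivalence, and Theorem \ref{main1} bounds the genus.
\end{proof}

We end with three classical families of curves.

\begin{corollary}
For all but finitely many curves $C$ in the following list, every smooth projective curve with a non-constant map to $C$ has a Ceresa cycle of infinite order modulo algebraic equivalence:
\begin{enumerate}
\item[i.] the curves $y^p=x^a(1-x)^b$, where $p$ is a prime and $a$, $b$, $-a-b$ are distinct and non-zero modulo $p$;
\item[ii.] the curves $x^k+y^l=1$ with $k,l\geq3$;
\item[iii.] in particular, the Fermat curves $F_N$.
\end{enumerate}
\end{corollary}

\begin{proof}
In i) the group $G$ is generated by $(\frac ap,\frac bp)$, and in ii) by $(\frac1k,0)$ and $(0,\frac1l)$. None of the equations (\ref{six}) holds identically on these groups, so Theorem \ref{main1} applies to $C$. If $C'\to C$ has degree $d$, the norm map between the Jacobians sends $\kappa(C')$ to $d\cdot\kappa(C)$ modulo algebraic equivalence.
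\end{proof}

\end{document}
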